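\documentclass{amsart}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}

\begin{document}

\title{Enumeration of 4-connected planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the generating function of rooted 4-connected planar maps,
counted by vertices and edges, is algebraic. It follows that the number
$f_n$ of labelled 4-connected planar graphs on $n$ vertices satisfies a
linear recurrence with polynomial coefficients, and that
$f_n\sim f\cdot n^{\alpha}\gamma^n n!$ with $\gamma$ algebraic and $\alpha$
rational. We do not determine the value of $\alpha$. The proof relates
4-connected graphs to a model of maps without connectivity constraints,
solves that model on a curve of genus zero, and inverts a change of
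variables in dimension nine.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

The generating functions of $k$-connected planar graphs are known for
$k\le3$. In this paper we treat the case $k=4$, and we derive the form of
the asymptotic number of 4-connected planar graphs.

Graphs are simple. A map is a connected graph embedded in the oriented
sphere, and it is rooted if one of its corners is distinguished. Let
$r_{n,m}$ be the number of rooted 4-connected maps with $n$ vertices and $m$
edges, let $f_{n,m}$ be the corresponding number of labelled planar graphs,
and put
$$
R(x,z)=\sum r_{n,m}x^nz^m,\qquad F(x,z)=\sum f_{n,m}\frac{x^n}{n!}z^m .
$$
By Whitney's theorem on unique embeddings, $R=4z\,\partial F/\partial z$. We
write $r_n$ and $f_n$ for the sums over $m$.

Tutte \cite{T62} counted 4-connected \emph{triangulations}, and Gao, Wanless
and Wormald \cite{GWW} counted 5-connected ones. For arbitrary faces we know
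of no earlier formula, functional equation or recurrence. Small cases have
been obtained by exhaustive generation \cite{BM}. The exponential growth of
$r_n$ lies between $27/4$, the value for 4-connected triangulations, and
$21.05$, the value for 3-connected maps \cite{BR}. Our main result is the
following.

\begin{theorem}\label{th:main}
The series $R(x,z)$ is algebraic over $\QQ(x,z)$.
\end{theorem}

\begin{corollary}\label{co:rec}
The series $F(x,z)$ is D-finite, and the numbers $f_n$ satisfy a linear
recurrence with polynomial coefficients.
\end{corollary}

The strategy is the one by which Gim\'enez and Noy \cite{GN} counted planar
graphs. One expresses a connectivity requirement as a change of variables
between generating functions, inverts it, removes the root by integration,
and studies the singularities. The obstacle for $k=4$ is that separations of
order three overlap, as they do at two adjacent vertices of degree three. We
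overcome it by cutting graphs through edges as well as through vertices.
There are then nine types of cuts of size at most three, and the function to
be inverted has nine variables.

Section~\ref{pre} defines the networks that we count. In
Section~\ref{sec:dec} we show that they satisfy the same equations as a model
of unconstrained maps with nine weights, and we express $R$ in terms of
networks. That model is solved in Section~\ref{sec:cubic}, and the inversion
is carried out in Section~\ref{sec:alg}. In Section~\ref{sec:est} we show that
the dominant singularity is unique, which gives our second result.

\begin{theorem}\label{th:est}
There are an algebraic number $\gamma$, a rational number $\alpha$ and
constants $f,r>0$ such that
$$
f_n\sim f\cdot n^{\alpha}\gamma^n n!,\qquad r_n\sim r\cdot n^{\alpha+1}\gamma^n .
$$
The expected number of edges of a random labelled 4-connected planar graph on
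$n$ vertices is asymptotic to $rn/(4f)$.
\end{theorem}

Our equations determine $R$ completely, but we have not eliminated the
auxiliary unknowns. In particular, we do not give a numerical value for
$\gamma$, and we do not prove the expected value $\alpha=-7/2$.

\medskip

Several ingredients have a history of their own. Tutte \cite{T63} and Mullin
and Schellenberg \cite{MS} counted 3-connected maps by inverting
substitutions; a bijective derivation is in \cite{FPS}. Bender, Gao and
Wormald \cite{BGW} passed from there to 2-connected graphs, and \cite{GN} to
connected and arbitrary ones. Higher connectivity has been handled for chordal
graphs of bounded tree-width \cite{CDNR}, where minimal separators are
cliques. Tuning weights so that the generating functions with short boundary
become trivial is a device from physics \cite{BIPZ}, used by Bouttier and
Guitter \cite{BG} for irreducible maps. The role of edges in separations of
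order three appears in the structure theorems of Grohe \cite{Gr} and of
Carmesin and Kurkofka \cite{CK}. Lemma~\ref{le:Y} is the known planar solution
of the cubic matrix model in an external field \cite{MaS}, and the reflection
used after it is modelled on the solution of the $O(n)$ model \cite{EK}. The
argument of Lemma~\ref{le:aper} follows the pattern theorems of \cite{Ke,BGR}.

\section{Preliminaries}\label{pre}

We use three standard results.

\begin{prop}[see \cite{AMR,Li}]\label{pr:closure}
Over a field of characteristic zero, algebraic power series are closed under
substitution of algebraic series without constant term, and under inversion of
maps with invertible Jacobian at the origin. Algebraic series are D-finite. If
a series in $\QQ[z][[x]]$ is D-finite, so are its primitive in $z$ vanishing
at $z=0$ and its value at $z=1$.
\end{prop}

\begin{prop}[see \cite{An,Ga} and {\cite[Ch.~VII]{FS}}]\label{pr:transfer}
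Let $\sum a_nx^n\in\QQ[[x]]$ be D-finite, and suppose that the common
denominator of $a_0,\dots,a_n$ grows at most exponentially. If its radius of
convergence $\rho\in(0,\infty)$ is its only singularity of modulus $\rho$,
then $a_n\sim c\,n^{\theta}(\log n)^k\rho^{-n}$, where $c\ne0$, $\theta\in\QQ$
and $k\ge0$ is an integer. If the series is algebraic, then $k=0$ and $\rho$
is algebraic.
\end{prop}

Let $B$ and $H$ be non-commuting letters. For a word $w$, let $\tau_0(w)$ count
the non-crossing partitions of its positions into pairs of letters $H$ and
blocks of letters $B$, each block of the latter kind having weight $x$.
Functions of words are always extended linearly, and $p^*$ denotes the
polynomial $p$ with its words reversed.

\begin{prop}[see \cite{NS}]\label{pr:free}
For $x=4$, the functional $\tau_0$ is the joint law of a semicircular operator
$H$ and a free Poisson operator $B$ with spectrum $[1,9]$, free from each
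other. In particular $\tau_0(pBp^*)\ge\tau_0(pp^*)>0$ for every real
polynomial $p\neq0$.
\end{prop}

We now define networks. Mark points on the boundary of a disc, labelled
clockwise by the letters of a word $w$. A \emph{diagram with boundary $w$} is a
simple graph drawn inside the disc, possibly empty or disconnected, together
with one arc from each marked point, all without crossings and up to
deformation. Each arc ends at a vertex and is called a \emph{$B$-leg} or an
\emph{$H$-leg}, except that two points labelled $H$ may instead share an arc,
called a \emph{chord}.

A vertex with a $B$-leg is a \emph{terminal}, and the other vertices are
\emph{inner}. The \emph{degree} of a vertex counts its edges and $H$-legs. For
a set $X$ of inner vertices, $\partial X$ consists of the neighbours of $X$
outside $X$ and the $H$-legs ending in $X$. As for neighbourhoods in any graph,
\begin{equation}\label{eq:sub}
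|\partial(X\cap Z)|+|\partial(X\cup Z)|\le|\partial X|+|\partial Z| .
\end{equation}
A nonempty set $X$ of inner vertices is \emph{bad} if $|\partial X|\le3$. A
\emph{network} is a diagram with no bad set.

Give weight $x$ to vertices and weight $z$ to edges, $H$-legs and chords. Let
$\tau(w)$ be the generating function of networks with boundary $w$. Then
$\tau(1)=1$, and $\tau$ is invariant under rotation and reversal of words. If
$|w|\le3$ there can be no inner vertex. Writing $y=1+z$, we find
\begin{equation}\label{eq:nine}
\begin{gathered}
\tau(B)=x,\quad \tau(H)=0,\quad \tau(B^2)=x+x^2y,\quad \tau(BH)=xz,\quad
\tau(H^2)=z,\\
\tau(B^3)=x+3x^2y+x^3y^3,\qquad \tau(B^2H)=xz(1+2xy),\\
\tau(BH^2)=xyz,\qquad \tau(H^3)=0 .
\end{gathered}
\end{equation}

A terminal with exactly one $B$-leg is \emph{isolated} if it has degree $0$,
and is a \emph{leaf} if it has degree $1$. Erasing an isolated terminal deletes
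its letter from the boundary, and erasing a leaf turns its letter into $H$.
Both operations are bijections between networks, and divide the weight by $x$.

A \emph{$k$-patch} is a simple graph drawn in a disc with $k$ pairwise
non-adjacent vertices, the \emph{poles}, numbered along the boundary. The other
vertices form its \emph{interior}. Interior vertices have weight $x$ and edges
have weight $z$.

A 3-patch is \emph{prime} if its interior has at least two vertices and every
nonempty proper subset of the interior has at least four neighbours. For
$0\le j\le3$, let $M_j$ count the prime patches in which $j$ prescribed poles
have degree $2$.

A 4-patch is \emph{good} if its interior is nonempty and every nonempty subset
of the interior has at least four neighbours. By planarity its interior is then
connected. Let $T_0$ count good patches. Let $T_1,T_2,T_2',T_3$ count those in
which one, two consecutive, two opposite, or three prescribed poles have degree
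$1$. Up to the polynomials that count networks without inner vertices,
\begin{equation}\label{eq:T}
\begin{gathered}
\tau(B^4)\equiv x^4y^4T_0,\qquad \tau(B^3H)\equiv x^3y^2T_1,\qquad
\tau(B^2H^2)\equiv x^2yT_2,\\
\tau(BHBH)\equiv x^2T_2',\qquad \tau(BH^3)\equiv xT_3 .
\end{gathered}
\end{equation}

\begin{lemma}\label{le:prime}
In a prime patch the interior is connected, each pole has at least two
neighbours, and any two poles have together at least three. Joining the poles
by a triangle gives a 4-connected graph.
\end{lemma}

\begin{proof}
A component of the interior has at most three neighbours, so it is the whole
interior. If a pole had at most one neighbour, removing one suitable vertex
from the interior would leave a set with at most three neighbours. If two poles
had only two neighbours, the rest of the interior would have at most three
neighbours and would be empty. Both interior vertices would then be adjacent to
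all three poles, which is impossible in a disc. Finally, a cut of size at most
three leaves a component that avoids the triangle. This component must be the
whole interior, and then there is no second component.
\end{proof}

\section{Decomposition of networks}\label{sec:dec}

When a boundary word begins with $B$, we call $v$ the terminal of that first
leg. In a network with boundary $BIJw$, where $I$ and $J$ are letters, a
\emph{route} is a path from the point $I$ or $J$ to a point of $w$ that runs
along edges, legs and chords and avoids $v$. The network is \emph{linked} if it
has two disjoint routes. A polynomial in $B,H$ is \emph{affine} if its degree
is at most one.

\begin{lemma}\label{le:unlinked}
Given $I$ and $J$, there are affine polynomials $L,L'$ over $\QQ[x][[z]]$ with
the following property. For every $w$, the unlinked networks with boundary
$BIJw$ are counted by $\tau(BLw)$, and those in which $v$ is isolated are
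counted by $x\tau(L'w)$.
\end{lemma}

\begin{proof}
Call a point \emph{live} if a route starts there, and \emph{dead} otherwise.
After $v$ is removed, the components of the dead points contain no inner
vertices, since these would form a bad set. Hence the networks with boundary
$BIw$ in which $I$ is dead are counted by $\tau(BI)\tau(Bw)/x$. Those in which
$I$ is live are counted by $\tau(B\widehat Iw)$, where
$\widehat I=I-\tau(BI)/x$.

For the same reason, the networks with boundary $BIJw$ and two dead points
contribute $\tau(BIJ)\tau(Bw)/x$. If only $I$ is dead the contribution is
$\tau(BI)\tau(B\widehat Jw)/x$. If only $J$ is dead, a route separates it from
$v$, and the contribution is $\tau(J)\tau(B\widehat Iw)$.

Suppose that both points are live and the network is unlinked. By Menger's
theorem some vertex lies on all routes. Let $p$ be the first such vertex. Then
$I$ and $J$ are joined to $p$ by two paths that avoid $v$ and meet only at $p$.
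After $v$ and $p$ are removed, every component contains a boundary point. The
components containing $I$ or $J$ form the \emph{front}. The others, with the
edge $vp$ if present, form the \emph{rear}. These two parts are attached to
complementary arcs of the boundary, so a curve through $v$ and $p$ separates
them. Cut along it, and give $p$ a new $B$-leg on each side. The front becomes a
network with boundary $BIJB$, having the two paths above and no edge $vp$. The
rear becomes a network with boundary $BBw$ whose second point is live.

Conversely, glue any such front and rear, and let $Z$ be a bad set of the
result. Then $p\in Z$. The set $\partial Z$ has an element on each of the two
paths of the front and one on a route of the rear, and therefore no other. The
parts of $Z\setminus\{p\}$ in the front and in the rear would be bad there, so
$Z=\{p\}$. Thus the gluing fails exactly when $p$ has a single $B$-leg and
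degree $2$ in the front, and is a leaf in the rear. Let $\Phi$ count all fronts
and $\Phi_2$ those of this special kind, without the weights of $v$ and $p$. The
last case contributes
$$
\Phi\,\tau(B\widehat Bw)-x\Phi_2\,\tau(B\widehat Hw).
$$

This proves the first claim. The second follows by requiring $v$ to be isolated
in each piece of these decompositions.
\end{proof}

Consider now a network with boundary $BHw$, and let $e$ be the arc at the point
$H$. To \emph{fold} the network is to slide the end of $e$ along the boundary
and the first leg until it reaches $v$. The result has boundary $Bw$ and the
same weight. We say that the network is \emph{obstructed} if the result is not a
network. For $j=0,1$ put
$$
K_j=M_jB^2-xM_{j+1}(BH+HB)+x^2M_{j+2}H^2 .
$$

\begin{lemma}\label{le:obs}
There are affine polynomials $L_0,L_1$ with coefficients in $z\QQ[x][[z]]$ with
the following property. For every $w$, the obstructed networks with boundary
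$BHw$ are counted by $\tau(B(K_0+L_0)w)$, and those in which $v$ is a leaf are
counted by $x\tau((K_1+L_1)w)$.
\end{lemma}

\begin{proof}
Folding may create a loop, a double edge, or else a bad set.

(a) A loop appears when $e$ ends at $v$. This contributes $z\tau(Bw)$, or
$xz\tau(w)$ if $v$ is a leaf.

(b) A double edge appears when $e$ ends at a neighbour $u$ of $v$. The region
enclosed by the two legs and the edge $uv$ is empty. Delete $uv$ and turn $e$
into a $B$-leg. We obtain a network with boundary $BBw$ whose first two
terminals are distinct and non-adjacent. If the inverse operation creates a bad
set $Z$, then $u\in Z$ and $v,e\in\partial Z$. So $Z\setminus\{u\}$ has at most
three boundary elements and is empty. We must therefore exclude only the cases
in which $u$ is isolated or a leaf. The contribution is
$$
z^2\Bigl(\frac{\tau(BBw)-\tau(Bw)}{y}-x\tau(Bw)-x\tau(B(H-z)w)\Bigr),
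$$
or $xz^2\tau((B-x-xH)w)$ if $v$ is a leaf.

(c) Suppose that the folded diagram is simple and has a bad set. Folding lowers
$|\partial X|$ only when $v,e\in\partial X$, and then by one. So all its bad sets
contain the end of $e$ and have exactly three boundary elements. By
(\ref{eq:sub}) they are closed under intersection. Let $X$ be the smallest one.
It has at least two vertices, as we are not in case (b). As in
Lemma~\ref{le:prime}, $X$ is connected and each element of $\partial X$ is
attached to it at least twice. Hence $\partial X$ consists of three vertices
$v,a,b$.

Consider the plane graph formed by the edges that meet $X$. A further vertex in
one of its bounded faces would belong to a bad set disjoint from $X$. If $a$ were
not on its outer face, $X\cup\{a\}$ would have only two boundary elements, and
likewise for $b$. An edge between two of $v,a,b$ in a bounded face would
disconnect $X$. So this graph is a prime patch, the rest of the diagram lies
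outside it, and $e$ is its first edge at $v$. Replace it by $B$-legs at $a$ and
$b$. We obtain a network $N$ with boundary $BBBw$ such that
\begin{itemize}
\item[(i)] $N$ is linked;
\item[(ii)] neither $a$ nor $b$ is both a leaf of $N$ and a pole of degree $2$.
\end{itemize}
Indeed, if (i) failed, Menger's theorem would give a bad set containing $X$ in
the original network. If (ii) failed, $\{a\}$ or $\{b\}$ would be bad.

Conversely, glue a prime patch with interior $X$ to a network $N$ satisfying (i)
and (ii), and unfold the first edge at $v$. Every nonempty subset of $X$ now has
at least four boundary elements, and $|\partial X|=4$. Every inner set containing
$X$ also has at least four, namely $v$, $e$ and one on each route. By
(\ref{eq:sub}), a bad set $Z$ is disjoint from $X$. Since $N$ is a network, $Z$
contains $a$ or $b$, and then $\partial Z$ has an element on a route. By
Lemma~\ref{le:prime}, $Z$ contains only one of these vertices, say $a$, and the
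rest of $\partial Z$ consists of two vertices of $X$. Then $Z\setminus\{a\}$ has at
most two boundary elements in $N$. Hence $Z=\{a\}$, contrary to (ii). So the
result is a network of type (c), with smallest set $X$.

Erasing a leaf preserves linkedness. By inclusion and exclusion on (ii), case (c)
contributes the part of $\tau(BK_0w)$ that comes from linked networks. By
Lemma~\ref{le:unlinked} this has the required form. Finally, $v$ is a leaf
exactly when it has degree $2$ in the patch and is isolated in $N$. This gives the
linked part of $x\tau(K_1w)$.
\end{proof}

Let $S(\xi,h)$ be a polynomial of degree at most three in commuting variables. We
write $S_B$ and $S_H$ for $\partial S/\partial\xi$ and $\partial S/\partial h$
evaluated at $(B,H)$, with $\xi h$ read as $(BH+HB)/2$.

\begin{lemma}\label{le:key}
There is a polynomial $S$ of degree three, without constant term, such that for
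every word $w$
\begin{align}
\tau(S_Hw)&=\sum_{w=w_1Hw_2}\tau(w_1)\tau(w_2),\label{eq:H}\\
\tau(Bw)+\tau(BS_Bw)&=x\tau(w)+\sum_{w=w_1Bw_2}\tau(w_1)\tau(Bw_2).\label{eq:B}
\end{align}
Its part of degree three is
\begin{equation}\label{eq:S3}
\tfrac13M_0\xi^3-xM_1\xi^2h+x^2M_2\xi h^2+\tfrac13(x-x^3M_3)h^3 .
\end{equation}
With $\varepsilon=\sqrt z$, the coefficients of $S(\xi,\varepsilon h)-h^2/2$ lie in
$\varepsilon\,\QQ[x][[\varepsilon]]$.
\end{lemma}

\begin{proof}
In a network with boundary $Bw$, look at what follows the first leg around $v$. If
there is nothing else, we get $x\tau(w)$. If it is another $B$-leg, the network
splits and we get the sum in (\ref{eq:B}). Otherwise the network is the fold of a
unique unobstructed network. By Lemma~\ref{le:obs}, equation (\ref{eq:B}) holds
with $S_B$ replaced by
$$
Q=K_0+L_0-H .
$$

In a network with boundary $Hw$, the first arc may be a chord, which gives $z$ times
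the sum in (\ref{eq:H}). Otherwise we turn it into a $B$-leg, ending at a vertex $v$.
If the inverse operation creates a bad set $Z$, then $Z\setminus\{v\}$ has at most
three boundary elements, so $Z=\{v\}$. Thus we obtain all networks with boundary
$Bw$, except those in which $v$ has a single $B$-leg and degree at most $2$. Degrees
$0$ and $1$ give $x\tau(w)+x\tau(Hw)$. Degree $2$ gives the folds of the unobstructed
networks in which $v$ is a leaf. Hence (\ref{eq:H}) holds with $S_H$ replaced by
$$
P=H/z-B+x+xH+x(H^2-K_1-L_1).
$$

The quadratic parts of $Q$ and $P$ are the two derivatives of (\ref{eq:S3}). So $S$
exists if the coefficient $p$ of $B$ in $P$ equals the coefficient $q$ of $H$ in $Q$.
To see this we use the commutator criterion of \cite{Vo}. We have
$$
QB-BQ+PH-HP=(p-q)(BH-HB).
$$
Apply the equation for $Q$ to $w$ and to $w^*$, and the equation for $P$ to $Hw$ and
to $wH$. Since $Q=Q^*$, this gives
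$$
\tau\bigl((QB-BQ+PH-HP)w\bigr)
=\sum_{w=w_1Iw_2}\bigl(\tau(w_1I)\tau(w_2)-\tau(w_1)\tau(Iw_2)\bigr),
$$
where $I$ runs over all letters of $w$. The sum telescopes to zero. On the other
hand, $\tau((BH-HB)BH)=-xz+O(z^2)$. Therefore $p=q$. The last assertion is read off
from $P$ and $Q$.
\end{proof}

It remains to express $R$ in terms of patches.

\begin{lemma}\label{le:R}
We have $R=x^3z^2(yM_0-M_1)-x^4z(\Lambda_0+\Lambda_1)$, where
\begin{align*}
\Lambda_0&=z^2\bigl(z^2M_0+2z(M_0-M_1)+M_0-3M_1+3M_2-M_3\bigr),\\
\Lambda_1&=y^2M_0(yT_0-T_1)-M_1(yT_1-T_2')-yM_1(T_1-T_2)+M_2(T_2-T_3).
\end{align*}
\end{lemma}

\begin{proof}
Let $t,u,v$ be consecutive vertices on the root face, with the root corner at $u$.
The edge $tv$ exists only if this face is a triangle. Deleting the edges among
$t,u,v$ leaves a prime patch, by 4-connectivity. Conversely, given a prime patch
$\Pi$, let $G=\Pi+tu+uv$. By Lemma~\ref{le:prime}, $G+tv$ is 4-connected. So $R$ is
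$x^3z^2yM_0$ minus the generating function of the graphs $G$ that are not
4-connected.

Such a graph is 3-connected, and each of its 3-cuts contains $u$ and separates $t$
from $v$. Consider the sets $X\ni t$ with $|\partial X|=3$ and
$v\notin X\cup\partial X$. By (\ref{eq:sub}) there is a smallest one. It is $\{t\}$
exactly when $t$ has degree $2$ in $\Pi$, which accounts for $x^3z^2M_1$. Otherwise
$X$ is the interior of a prime patch with poles $u,a,b$, whose first edge at $u$ is
$ut$. Deleting $X$ and the edge $uv$ leaves a network $N$ with distinct terminals
$u,a,b,v$ in this cyclic order, and
\begin{itemize}
\item[(i)] $a$ and $b$ are joined to $v$ in $N-u$ by paths meeting only at $v$;
\item[(ii)] $u,a,b$ have degree at least $4$ in $G$.
\end{itemize}

Conversely, these conditions imply that $\Pi$ is prime. Suppose that $Z$ is a
nonempty proper subset of $V(G)\setminus\{t,u,v\}$ with $|\partial Z|\le3$. If $Z$ is
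disjoint from $X$, the argument of Lemma~\ref{le:obs} gives $Z=\{a\}$ or $\{b\}$,
contrary to (ii). Otherwise (\ref{eq:sub}) gives $|\partial(X\cup Z)|\le2$. By (i)
this boundary is $\{u,v\}$, so $X\cup Z=V(G)\setminus\{u,v\}$ and $v\in\partial Z$. The
set $X\setminus(Z\cup\partial Z)$ has its neighbours in $\{u\}\cup(X\cap\partial Z)$,
so it is empty. Since $X\setminus Z$ properly contains $\{t\}$, the set $\partial Z$
consists of $v$ and two vertices of $X$. These are then the only neighbours of $u$,
again contrary to (ii).

If $N$ has no inner vertex, (i) forces the edges $av$ and $bv$, and only $ua$ and
$ab$ are optional. Condition (ii) excludes degree $2$ at one pole if one of these two
edges is missing, and at all three poles if both are. This gives $\Lambda_0$.

Otherwise $N$ is a good patch with optional edges $ua,ab,bv$. If (i) fails, an inner
vertex $p$ separates $v$ from $a$ and $b$ in $N-u$. There is no inner vertex on the
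side of $v$, since that side is attached only to $u,v,p$. So (i) fails exactly when
$v$ has degree $1$ in $N$. The condition on $u$ holds automatically. Inclusion and
exclusion over the failure of (ii) at $a$ and at $b$ gives the four terms of
$\Lambda_1$.
\end{proof}

\section{Analysis of the cubic model}\label{sec:cubic}

We now study equations (\ref{eq:H}) and (\ref{eq:B}) for
$$
S=\frac{h^2}{2}+\sum_{1\le i+j\le3}g_{ij}\,\xi^ih^j,
$$
where $\mathbf g=(g_{ij})$ are nine independent variables. By induction on the order
in $\mathbf g$ and on the length of the word, there is at most one rotation-invariant
solution $\tau_{\mathbf g}$ in power series with $\tau_{\mathbf g}(1)=1$. The same
holds when the $g_{ij}$ are replaced by series without constant term.

A solution is given by unconstrained maps. Inside a disc with boundary $w$, place any
number of small discs, each carrying a cyclic word $B^iH^j$. Such a disc has weight
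$-g_{ij}$ times the number of rotations that fix its word. Pair up all points $H$, and
join all points $B$ to vertices of weight $x$, so that the whole picture is connected
and planar. Following the first arc gives (\ref{eq:H}), and looking at the next leg
around the first vertex gives (\ref{eq:B}). In each case, either the picture splits or
a small disc merges with the boundary. For $\mathbf g=0$ we recover $\tau_0$.

The goal of this section is the following statement.

\begin{prop}\label{pr:alg}
For $|w|\le4$, the series $\tau_{\mathbf g}(w)\in\QQ[x][[\mathbf g]]$ is algebraic over
$\QQ(x,\mathbf g)$.
\end{prop}

Throughout the section we write $\tau$ for $\tau_{\mathbf g}$. We first bring $S$ to a
normal form. Put
$$
\kappa=\partial_h^3S,\qquad \omega=2\kappa^2,\qquad c=\partial_h^2S,\qquad
A=c^2-2\kappa\,\partial_hS .
$$
Then $c$ is affine, $A=a_0+a_1\xi+a_2\xi^2$ does not depend on $h$, and both equal $1$
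at $\mathbf g=0$. For a cubic $U(\xi)$ with coefficients in $\QQ(\mathbf g)$ we have
$S=(c^3/3-cA)/\omega+U$. Regarding $c$ as a polynomial in $B$ and $H$, we get
\begin{equation}\label{eq:normal}
S_H=\frac{c^2-A(B)}{2\kappa},\qquad
S_B=U'(B)-\frac{a_1c+a_2(Bc+cB)}{\omega}+\frac{\partial_\xi c}{\kappa}\,S_H .
\end{equation}
Define a series $\delta$ without constant term, and functions $\sigma$ and $Y$, by
$$
\sigma(\xi)=\sqrt{A(\xi)+\delta},\qquad
\delta=-\omega\,\tau\Bigl(\frac1{\sigma(B)}\Bigr),\qquad
Y(s)=s+\frac\omega2\,\tau\Bigl(\frac1{\sigma(B)(s+\sigma(B))}\Bigr).
$$

\begin{lemma}\label{le:Y}
Let $q(\xi)=U'(\xi)-A'(\xi)Y(\sigma(\xi))/\omega$. Then $q\in\QQ[x,\xi][[\mathbf g]]$, it
vanishes at $\mathbf g=0$, and for every polynomial $f$
$$
\tau(f(B)c)=\tau\bigl(f(B)Y(\sigma(B))\bigr),\qquad \tau(f(B)S_B)=\tau(f(B)q(B)).
$$
\end{lemma}

\begin{proof}
Define a linear map $E$ from words to $\QQ[x,\xi][[\mathbf g]]$ by
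$$
E[1]=1,\qquad E[Bw]=\xi E[w],\qquad E[S_Hw]=\sum_{w=w_1Hw_2}\tau(w_1)E[w_2].
$$
As $S_H=H+O(\mathbf g)$, this is a recursion on the order and the length. The same
induction, with (\ref{eq:H}), shows that $E[wB]=\xi E[w]$ and
$\tau(f(B)w)=\tau\bigl(f(B)\,E[w](B)\bigr)$. It is enough to prove that
$E[c]=Y(\sigma(\xi))$, for then $q=E[S_B]$ by (\ref{eq:normal}).

We work with power series in $\mathbf g$ and $\theta-1$. Take $w=1/(\theta+c)$ in the
recursion, and let $\varphi(\theta)=\theta^2+\omega\tau(w)$. We obtain
$E[(c^2-A(B))w]=-\omega\tau(w)E[w]$, that is,
$$
\bigl(\varphi(\theta)-A(\xi)\bigr)E[w]=\theta-E[c].
$$
Since $E[w]$ is invertible, setting $\theta=E[c]$ gives $E[c]=\psi(A(\xi))$, where $\psi$
is the inverse function of $\varphi$. Next set $\theta=\psi(a)$, solve for $E[w]$, replace
$\xi$ by $B$ and apply $\tau$. The result is
\begin{equation}\label{eq:MS}
\psi(a)^2+\omega\,\tau\Bigl(\frac{\psi(a)-\psi(A(B))}{a-A(B)}\Bigr)=a .
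\end{equation}
This equation has only one solution in power series in $\mathbf g$ and $a-1$ with
constant term $1$, because $\omega$ has order two and a divided difference lowers the
order by at most one.

Let $s=\sqrt{a+\delta}$, write $\sigma$ for $\sigma(B)$, and put
$j=\tau(1/(\sigma(s+\sigma)))$. Then $Y(s)=s+\omega j/2$, and
$$
sj=\tau\Bigl(\frac1\sigma\Bigr)-\tau\Bigl(\frac1{s+\sigma}\Bigr),\qquad
\tau\Bigl(\frac{Y(s)-Y(\sigma)}{s^2-\sigma^2}\Bigr)
=\tau\Bigl(\frac1{s+\sigma}\Bigr)-\frac\omega4j^2 .
$$
The second identity uses that $1/(\sigma'(\sigma+\sigma'))$ symmetrizes to
$1/(2\sigma\sigma')$. With $Y(s)$ in place of $\psi(a)$, the left side of (\ref{eq:MS}) is
therefore $s^2+\omega\tau(1/\sigma)=a$. Hence $\psi(a)=Y(s)$.
\end{proof}

\begin{lemma}\label{le:W}
The function $W(\xi)=\tau(1/(\xi-B))$ is algebraic over $\QQ(x,\mathbf g,\xi)$.
\end{lemma}

\begin{proof}
Take $x$ near $4$ and $\mathbf g$ small. As there are only exponentially many planar maps
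of each size, $|\tau(w)|\le C^{|w|}$ for a constant $C\ge10$. Let $D$ be the disc
$|\xi|<2C$. The series $\delta$, $\sigma$ and $Y\circ\sigma$ converge for $\xi\in D$ and
small $\mathbf g$. So does $q$, since its product with a power of $\kappa$ does.

\emph{Continuation of $W$.} Equation (\ref{eq:B}) with $w=1/(\xi-B)$ reads
\begin{equation}\label{eq:quad}
\xi W^2+(x-1-\xi-\xi q(\xi))W+1+\tau\Bigl(\frac{\xi q(\xi)-Bq(B)}{\xi-B}\Bigr)=0 .
\end{equation}
Its coefficients are analytic in $D$. At $x=4$ and $\mathbf g=0$ the discriminant is
$(\xi-1)(\xi-9)$, and $W$ is the root that is regular at $0$. By Rouch\'e's theorem, $W$ is
analytic on the Riemann sphere outside a slit $\Gamma$ close to $[1,9]$. Put
$V(\xi)=1+U'(\xi)-(x-1)/\xi$. The sum of the roots of (\ref{eq:quad}) shows that, across
$\Gamma$, the function $V-W$ continues to
$$
\Theta(\xi,s)=W(\xi)+A'(\xi)Y(s)/\omega,\qquad s=\sigma(\xi).
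$$

We regard $\Theta$ as a function on the conic $\mathcal C$ given by $s^2=A(\xi)+\delta$. Let
$\xi_0=-a_1/(2a_2)$ and $\tilde\xi=2\xi_0-\xi$. We restrict $\mathbf g$ to an open set on
which $\kappa a_2\ne0$, the conic is smooth, and $|\xi_0|>2C$. Such a set exists: along a
generic ray to the origin $\xi_0\to\infty$ and $\delta\to0$, while $A(\xi_0)$ has a nonzero
limit. Partial fractions give
$$
\frac{Y(s)+Y(-s)}{\omega}=-\tau\Bigl(\frac1{A(\xi)-A(B)}\Bigr)
=\frac{W(\tilde\xi)-W(\xi)}{A'(\xi)} .
$$
Since $A'(\tilde\xi)=-A'(\xi)$, this says that $\Theta$ is invariant under the involution
$\iota(\xi,s)=(\tilde\xi,-s)$.

Let $\Gamma^+$ be the lift of $\Gamma$ on which $s=\sigma(\xi)$. Outside $\Gamma^+$, the
formula for $\Theta$ can fail to be analytic at a finite point only if $-s\in\sigma(D)$. The
involution exchanges these points with those at which $s\in\sigma(D)$. Hence $\Theta$ is
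analytic at all finite points outside $\Gamma^+\cup\iota\Gamma^+$. The two points at infinity
of $\mathcal C$ are fixed by $\iota$, and there $Y(s)=s-\delta/(2s)+O(s^{-2})$. With
$\Xi=(\xi-\xi_0)^2$ this gives
\begin{equation}\label{eq:inf}
\Theta=\pm\lambda(\Xi+\nu)+o(1),\qquad \lambda^2=\frac{4a_2^3}{\omega^2},\qquad
\nu=\frac{A(\xi_0)}{2a_2},
\end{equation}
with opposite signs at the two points.

\emph{A curve of genus zero.} The quotient $\mathcal C/\iota$ is a sphere. Slit it along the
image of $\Gamma^+$, slit the $\xi$-sphere along $\Gamma$, and glue the two crosswise. The result is again a sphere. It carries the meromorphic function $\Xi$,
and a meromorphic function $\eta$ equal to $V-W$ on the $\xi$-sphere and to $\Theta$ on
$\mathcal C/\iota$.

The function $\Xi$ has a double pole on the first sheet, two simple poles on the second, and
one double zero on each. Choose a coordinate $\zeta$ that places these poles at $\infty,0,1$.
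Then
$$
\Xi=\frac{N(\zeta)^2}{\zeta(\zeta-1)}
$$
for a quadratic polynomial $N$. The function $\eta$ has a pole of order at most two at $\infty$.
Its other poles are simple, and lie at $0$, at $1$, and at the point $\zeta_0$ of the first sheet
where $\xi=0$. Note that $\xi_0^2=\Xi(\zeta_0)$.

The triple $(N,\zeta_0,\xi_0)$ thus depends on four parameters. Given this triple, $\eta$ lies in
a linear space of dimension six, and it satisfies three linear conditions. By (\ref{eq:inf}), the
coefficients of $\Xi$ in its expansions at $0$ and $1$ are opposite, and so are the constant terms.
Moreover, the coefficients of $1/\xi$ at $\zeta_0$ and at $\infty$ are $1-x$ and $-x$, so their
difference is $1$. Evaluated on $\Xi$, $1$ and $\eta$, the three linear forms give a nonsingular
triangular matrix, so they are independent. Hence $(N,\zeta_0,\xi_0,\eta)$ ranges in an algebraic
family of dimension at most $4+6-3=7$.

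Up to finitely many choices of square roots, a member of this family determines algebraically the
seven numbers
\begin{equation}\label{eq:seven}
x,\quad \xi_0,\quad \lambda^2,\quad \nu,\quad\text{and the three coefficients of }U'.
\end{equation}
Together with $\xi$, it also determines $W(\xi)=V(\xi)-\eta$. These nine numbers therefore satisfy
a fixed nonzero polynomial relation. Now the quantities (\ref{eq:seven}) are rational functions of
$x$ and $\mathbf g$. They are algebraically independent, because generic $A$, $\omega$ and $U$ arise
from $S=(c^3/3-cA)/\omega+U$ with $c=\kappa h$. So the relation is a nontrivial equation for $W$.
\end{proof}

\medskip
\noindent\emph{Proof of Proposition \ref{pr:alg}.}
By Lemma~\ref{le:W}, all the $\tau(B^k)$ are algebraic. Let $W_1(\xi)=\tau(c/(\xi-B))$. By
Lemma~\ref{le:Y}, $W_1-(Y\circ\sigma)W$ is analytic in $D$, so $W_1$ is regular at $0$ as well as at
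$\xi_0$. Equation (\ref{eq:quad}) shows that $\tau(Bq(B)/(\xi-B))$ is algebraic. Hence so is
$$
\tau\Bigl(\frac{B(B-\xi_0)}{\xi-B}\,c\Bigr)
=\xi(\xi-\xi_0)W_1(\xi)-\tau\bigl((\xi+B-\xi_0)c\bigr).
$$
Evaluating at $\xi=0$ and $\xi=\xi_0$, we see that $\tau(c)$ and $\tau(Bc)$ are algebraic. The same is
then true of $W_1$ and of all the $\tau(B^kc)$.

By (\ref{eq:normal}), equation (\ref{eq:H}) with $w=1,B,B^2,c,cB,c^2$ gives in turn the values of $\tau$
on $c^2,c^2B,c^2B^2,c^3,c^3B,c^4$. The only cyclic word of length at most four that remains is $BcBc$.
It occurs in (\ref{eq:B}) for $w=c$, with coefficient $-a_2/\omega\neq0$. Finally, $H$ is an affine
function of $B$ and $c$ over $\QQ(\mathbf g)$. \qed

\section{Algebraicity of $R(x,z)$}\label{sec:alg}

Let $\Psi(\mathbf g)$ be the vector of the nine series $\tau_{\mathbf g}(B^iH^j)$, where $1\le i+j\le3$.
This is the function that has to be inverted.

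\begin{lemma}\label{le:jac}
The Jacobian matrix of $\Psi$ at $\mathbf g=0$ is invertible over $\QQ(x)$.
\end{lemma}

\begin{proof}
Its determinant is a polynomial in $x$, so it suffices to take $x=4$. Let a dot denote the derivative at
$\mathbf g=0$ along a real vector in the kernel. Then $\dot\tau$ vanishes on all words of length at most
three. Differentiating (\ref{eq:H}) and (\ref{eq:B}) for $|w|\le2$ leaves
$$
\tau_0(\dot S_Hw)=0,\qquad \tau_0(B\dot S_Bw)=0 .
$$
Both $\dot S_H$ and $\dot S_B$ have degree at most two and are invariant under reversal. Take $w=\dot S_H$
in the first equation and $w=\dot S_B$ in the second. Proposition~\ref{pr:free} gives
$\dot S_H=\dot S_B=0$, so the vector is zero.
\end{proof}

\medskip
\noindent\emph{Proof of Theorem \ref{th:main}.}
Let $\tau$ again count networks, and let $S$ be as in Lemma~\ref{le:key}. Let $\mathbf g(\varepsilon)$ be the
vector of coefficients of $S(\xi,\varepsilon h)-h^2/2$, so that $\mathbf g(0)=0$. Equations (\ref{eq:H}) and
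(\ref{eq:B}) keep their form when $H$ is rescaled. By uniqueness of their solution,
$$
\tau(w)=\varepsilon^{j}\,\tau_{\mathbf g(\varepsilon)}(w)
$$
for every word $w$ with $j$ letters $H$.

By (\ref{eq:nine}), the entries of $\Psi(\mathbf g(\varepsilon))$ are polynomials in $x$ and $\varepsilon$. By
Propositions~\ref{pr:closure} and~\ref{pr:alg} and Lemma~\ref{le:jac}, the inverse of $\Psi$ is algebraic. Hence
$\mathbf g(\varepsilon)$ is algebraic, and so is $\tau(w)$ for $|w|=4$. The series $M_j$ are then algebraic by
(\ref{eq:S3}), and the series counting good patches are algebraic by (\ref{eq:T}). Lemma~\ref{le:R} completes
the proof. \qed

\medskip
Corollary~\ref{co:rec} follows from Proposition~\ref{pr:closure}, since $F$ is the primitive of $R/(4z)$.

\section{Asymptotic estimates}\label{sec:est}

A 4-connected planar graph on $n$ vertices has between $2n$ and $3n$ edges. Therefore
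\begin{equation}\label{eq:sand}
\frac{r_n}{12n}\le\frac{f_n}{n!}\le\frac{r_n}{8n},
\end{equation}
and $R(x,1)$ and $F(x,1)$ have the same radius of convergence $\rho=\gamma^{-1}$. It is positive and finite by
the bounds in the introduction.

\begin{lemma}\label{le:aper}
The only singularity of $F(x,1)$ or $R(x,1)$ on the circle $|x|=\rho$ is $x=\rho$.
\end{lemma}

\begin{proof}
An \emph{insertion} on an edge $uv$ of a 4-connected planar graph $G$ subdivides it, and joins the new vertex to
one further vertex on each of the two incident faces. This preserves 4-connectivity. Indeed, a cut of size at most
three that avoids the new vertex is a cut of $G$. One that contains it yields a cut of size at most two in $G-uv$.

A \emph{string of length} $k\in\{3,4\}$ is a path $p_0p_1\dots p_{k+1}$ whose vertices are all adjacent to two
further vertices $a$ and $b$, where $p_1,\dots,p_k$ have degree $4$ and the two ends have larger degree. Then
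$\{p_1,\dots,p_k\}$ is a component of the subgraph induced by the vertices of degree $4$.

An insertion changes a string of length $3$ into one of length $4$. The inverse operation, contracting $p_2p_3$,
also preserves 4-connectivity. Otherwise some 4-cut would contain $p_2$ and $p_3$. Since $p_2$ has neighbours on two
sides of it, this cut would separate $a$ from $b$, which have six common neighbours. Neither operation affects the
other strings. Consequently
\begin{equation}\label{eq:strings}
F(x,z)=\sum_G\frac{x^{n(G)}z^{m(G)}(1+xz^3)^{s(G)}}{|\mathrm{Aut}(G)|},
\end{equation}
where $G$ runs over the isomorphism types with no string of length $4$, and $n,m,s$ count vertices, edges and strings.

Next we show that graphs with few strings are rare. Let $r_n(\beta)$ count the rooted 4-connected maps with $n$
vertices and fewer than $\beta n$ strings. In such a map we can choose $\lfloor n/3\rfloor$ edges, no two of them
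consecutive on a face, avoiding the edge that follows the root corner. Select $k=\lceil\beta n\rceil$ of them. On each
selected edge, make nine insertions $q_1,\dots,q_9$, joined to the vertices $a$ and $b$ that follow the edge on its two
faces. Then make insertions on $q_2a$ and $q_8a$. Now $q_3\dots q_7$ is a string.

Each such modification adds eleven vertices of degree at most five, and creates a bounded number of strings. It can be
undone in a bounded number of ways once $q_3\dots q_7$ is known. The resulting map has $O(k)$ strings, so for an
absolute constant $C$
$$
r_n(\beta)\binom{\lfloor n/3\rfloor}{k}\le C^k\,r_{n+11k}.
$$
Hence $\limsup r_n(\beta)^{1/n}\le\gamma\,(4C\beta\gamma^{11})^{\beta}$. We fix $\beta>0$ small enough for this to be
less than $\gamma$.

Let $|x_0|=\rho$ and $x_0\neq\rho$. By the choice of $\beta$, the terms of (\ref{eq:strings}) with $s<\beta n$ converge
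uniformly near $(x_0,1)$. For the other terms, choose $\theta<1$ and then $\rho_1<\rho$ such that
$|1+x_0|<\theta(1+\rho_1)$ and $\rho\,\theta^\beta<\rho_1$. Near $(x_0,1)$, each of these terms is bounded by its value at
$(\rho_1,1)$. So $F$ continues analytically to $(x_0,1)$, and the same is true of $R=4z\,\partial F/\partial z$.
\end{proof}

\medskip
\noindent\emph{Proof of Theorem \ref{th:est}.}
The series $R(x,1)$ is algebraic and has integer coefficients. Proposition~\ref{pr:transfer} and Lemma~\ref{le:aper} give
the estimate for $r_n$, with $\gamma$ algebraic and $\alpha$ rational.

The series $F(x,1)$ is D-finite. The denominator of $f_n/n!=\sum_m r_{n,m}/(4m)$ divides $4\,\mathrm{lcm}(1,\dots,3n)$, which
grows exponentially. So Proposition~\ref{pr:transfer} applies to $F(x,1)$ as well. By (\ref{eq:sand}), the exponent of $n$ is
$\alpha$ and there is no logarithmic factor. Finally, the expected number of edges is exactly $n!\,r_n/(4f_n)$. \qed

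\section{Concluding remarks}

Labelled planar graphs have the exponent $-7/2$ at each lower level of connectivity \cite{BR,BGW,GN}, and we expect the same
here. To decide this, and to compute $\gamma$, one has to find the first singularity along the branch selected in
Section~\ref{sec:alg}. The parametrization in Lemma~\ref{le:W} is a natural starting point for that computation, which we have
not carried out.

The method does not extend directly to 5-connected planar graphs. Cuts of size four should lead to a polynomial $S$ of degree
four, whereas Lemma~\ref{le:Y} relies on $S_H$ being quadratic.

\section*{Appendix}

We record a check of Lemma~\ref{le:R}. The 4-connected planar graphs with at most eight vertices are the bipyramids over the
square, the pentagon and the hexagon, and the square antiprism with zero, one or two added diagonals. From their triangular faces
one reads
\begin{align*}
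M_0&=x^3z^9+3x^4z^{12}+x^5(3z^{13}+15z^{14}+12z^{15})+O(x^6),\\
M_1&=x^3z^9+2x^4z^{12}+x^5(3z^{13}+10z^{14}+6z^{15})+O(x^6),\\
M_2&=x^3z^9+x^4z^{12}+O(x^5),\qquad M_3=x^3z^9+O(x^5).
\end{align*}
The five series counting good patches are all $xz^4+O(x^2)$. Lemma~\ref{le:R} then gives
$$
R=x^6z^{12}+3x^7z^{15}+x^8(4z^{16}+17z^{17}+12z^{18})+O(x^9),
$$
which agrees with the sum of $4m/|\mathrm{Aut}(G)|$ over these six graphs.

\end{document}
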